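\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\begin{document}
\title{On the invariants of parabolic geometries.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct scalar invariants, and invariant differential operators on
densities, for all parabolic geometries at once. For generic weights the
construction yields every invariant operator. For a maximal parabolic it yields
all scalar invariants of a given order outside a finite-dimensional space. For
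the $|1|$-graded geometries it yields all operators above an explicit degree, at
every real weight, and together with a Casimir projection it yields all scalar
invariants outside one finite-dimensional space. We also prove that the scalar
invariants obey a Hilbert--Mumford criterion, although the structure group is not
reductive. It follows that a real-analytic Riemannian conformal structure, or
strictly pseudoconvex CR structure, is determined near any point by the values
of its scalar invariants at that point.
\end{abstract}

\section{Introduction}

In \cite{A}, Alexakis constructs conformally invariant operators on densities
from the ambient metric. He shows, under certain restrictions on the weights,
that the construction is complete when the degree is at most the dimension. That
work belongs to the program, begun by Fefferman \cite{F}, of describing the local
invariants of parabolic geometries. The completeness theorems known to us treat
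one geometry at a time, and they concern conformal, CR or projective structures.
In this paper we treat all parabolic geometries together.

There are two completeness questions. The first is algebraic: is every invariant
obtained by an explicit construction? We define {\it Weyl invariants} for an
arbitrary parabolic geometry, using only the Cartan curvature, tractor derivatives
and contractions, and we prove four theorems of this kind (theorems
\ref{generic}--\ref{ahs}).

The second question is geometric: do the invariants determine the structure? For
Riemannian metrics this follows from the compactness of the orthogonal group. A
parabolic group is not even reductive, and polynomial invariants of such groups
can fail to separate closed orbits. We show that on jets of parabolic geometries
they behave as in the reductive case (theorems \ref{null} and \ref{rankone}).

The main difficulty in the first question is that the operators which remove
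tractor indices degenerate in a band of weights. We cross this band by showing
that a natural tractor of high degree is a sum of products of natural tractors
whose weights lie above the band. The proof is a Koszul complex argument on the
flat model.

Our results stop short of a full classification. At non-generic weights they
leave out the operators of low degree, and there the algebraic theorems assume
that the parabolic is maximal. For scalar invariants of $|1|$-graded geometries,
what is left out is a finite range of weights, which we bound explicitly.
\newline

{\it Outline of the paper:} Sections 2 and 3 contain the definitions and
notation. In section 4 we construct the invariants, and in section 5 we state the
results. The algebraic theorems are proven in sections 6 and 7, and the geometric
ones in section 8. The appendix shows that $|1|$-graded geometries have free jets.
\newline

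{\it History of the problem and strengthening of existing results:} The ambient
metric \cite{FG} and the algebraic theory of Bailey, Eastwood and Graham
\cite{BEG} describe the scalar conformal invariants in odd dimensions. They also
describe the even-dimensional conformal invariants and the CR invariants up to a
finite order. Hirachi \cite{H} completed the CR case, and Graham and Hirachi
\cite{GH} announced the even-dimensional one. Invariants of densities are treated
in \cite{EG}, \cite{BEG}, \cite{A}. The closest earlier work is that of Gover
\cite{G1}, \cite{G2}, who used tractor calculus to obtain almost all invariants of
projective and of conformal structures. For those two geometries theorems
\ref{generic}--\ref{ahs} largely overlap with these papers, whose bounds are often
better. For the other geometries we know of no earlier completeness theorem of
this kind.

We borrow several ideas. The scheme of multiplying an invariant by a canonical
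tractor $X$, and then removing $X$ with an operator $D$, is from \cite{BEG},
\cite{G2}. The fundamental derivative is from \cite{CG}. The use of the curved
Casimir operator to build splitting operators is due to \v Cap and Sou\v cek
\cite{CSo}. Lemma \ref{acyclic} is a form of the Beilinson--Bernstein vanishing
theorem \cite{BB}, and the induction in section 7 is modelled on
Castelnuovo--Mumford regularity.

As for the geometric question, normal forms such as that of Chern and Moser
\cite{CM} reduce equivalence to an orbit problem for the parabolic group, and
rational invariants separate generic orbits \cite{KL}. Theorems \ref{null} and
\ref{rankone} use polynomial invariants and need no genericity. To our knowledge
they are new even for conformal and CR structures.
\newline

{\it Applications:} Theorems \ref{degree} and \ref{ahs} cover almost Grassmannian,
almost quaternionic, almost Lagrangian and almost spinorial structures, with
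torsion, and the two exceptional $|1|$-graded geometries. Theorem \ref{rankone}
solves the local equivalence problem by scalar invariants for real-analytic
conformal, CR, quaternionic contact and octonionic contact structures of definite
signature. This includes points where the curvature vanishes to high order.

\section{Formulation of the problem.}

We refer to \cite{CS} for parabolic geometries. Let
$\g=\g_-\oplus\g_0\oplus\p_+$ be the complexification of a real graded semisimple
Lie algebra, with grading element $E$. Put $\p=\g_0\oplus\p_+$, and assume that
$\p$ contains no simple ideal of $\g$. A geometry of this type on a manifold of
dimension $n=\dim\g_-$ is a principal bundle $\cG$ with a Cartan connection
$\omega$. The complex vector fields $L_\xi=\omega^{-1}(\xi)$, $\xi\in\g$, satisfy
\begin{equation}\label{comm}
[L_\xi,L_\eta]=L_{[\xi,\eta]-\kappa(\xi,\eta)}.
\end{equation}
Here $\kappa$ is the curvature function, and $\kappa(\xi,\eta)=0$ if $\xi\in\p$.
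The geometry is {\it regular} if $\kappa$ has positive homogeneity with respect to
the grading. We fix once and for all a class of regular geometries of the given
type. It may consist of all normal geometries, or of those satisfying further
conditions, such as integrability or self-duality.

A {\it weight} is a character $\lambda$ of $\p$, and $\C_\lambda$ is the
corresponding module. A {\it density of weight $\lambda$} is a local function $f$
on $\cG$ with $L_\eta f=\lambda(\eta)f$ for all $\eta\in\p$.

\begin{definition}
Let $A$ be the algebra of functions, on the disjoint union of the bundles $\cG$ in
our class, generated by
\begin{equation}\label{gens}
L_{\xi_1}\cdots L_{\xi_j}\langle\varphi,\kappa(\eta,\zeta)\rangle,
\qquad \xi_1,\dots,\xi_j,\eta,\zeta\in\g,\quad\varphi\in\g^*.
\end{equation}
Let $\fa$ be the ideal which they generate. Given a weight $\lambda_0$, let $A_q$
be the $A$-module spanned by the products of $q$ factors
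$L_{\xi_1}\cdots L_{\xi_j}f$. Here $f$ is an arbitrary density of weight
$\lambda_0$, and elements of $A_q$ are viewed as functions of $f$ as well. We put
$\chi=q\lambda_0$ and $A_0=A$.
\end{definition}

\begin{definition}
An invariant operator of weight $\nu$ is an element $I\in A_q$ with
$L_\eta I=\nu(\eta)I$ for all $\eta\in\p$. It has degree at least $d$ if
$I\in\fa^dA_q$. When $q=0$ we call $I$ a scalar invariant. A scalar invariant has
order at most $K$ if it is a polynomial in the functions (\ref{gens}) with
$j\le K$.
\end{definition}

For conformal structures these are the usual polynomial invariants, both even and
odd. Indeed, in exponential coordinates the Taylor coefficients of $\omega$ are
polynomials in the functions (\ref{gens}); see (\ref{radial}) below.

By (\ref{comm}), the operators $L_\eta$, $\eta\in\p$, make $A_q$ a $\p$-module.
Commuting them to the right, we may take all $\xi_i\in\g_-$ in (\ref{gens}), and
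likewise for $f$. Regularity then has the following consequences.

\begin{enumerate}
\item The eigenvalues of $E$ on $\fa^dA_q$ lie in
$\chi(E)-d-\mathbb Z_{\ge0}$, and the eigenspaces are finite-dimensional. In
particular $A=\C\oplus\fa$, the action of $\p$ is locally finite, and each
eigenspace of $A_q$ meets $\fa^dA_q$ trivially for large $d$.
\item The operators $L_\xi$ make $\gr_d=\fa^dA_q/\fa^{d+1}A_q$ a $\g$-module,
because the curvature term in (\ref{comm}) raises the degree.
\end{enumerate}

\section{Notational Conventions}

We choose a Cartan subalgebra in $\g_0$, and positive roots which include the roots
of $\p_+$. The simple roots that occur in $\p_+$ are $\alpha_1,\dots,\alpha_r$, and
$\varpi_1,\dots,\varpi_r$ are the corresponding fundamental weights. Every weight
is a combination $\sum\lambda_i\varpi_i$. We call it real if the $\lambda_i$ are
real, and we compare real weights coordinatewise. We put
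$\Lambda=\bigoplus\mathbb Z\varpi_i$ and $\varpi=\sum\varpi_i$. The parabolic is
{\it maximal} if $r=1$.

Let $\rho$ be half the sum of the positive roots, and put
$c(\mu)=|\mu+\rho|^2-|\rho|^2$. Let $\delta\in\Lambda$ be the sum of the roots of
$\p_+$. When $r=1$ we write $\delta=k\varpi$. If $w_0$ is the longest element of
the Weyl group of $\g_0$, then $w_0$ fixes each $\varpi_i$, and
\begin{equation}\label{w0}
\rho-\delta=-w_0\rho .
\end{equation}

The module $V_i$ is the irreducible $\g$-module of highest weight $\varpi_i$, with
highest vector $v_i$. For $\sigma=\sum m_i\varpi_i\ge0$ in $\Lambda$ we put
$V_\sigma=\bigotimes V_i^{\otimes m_i}$ and
$v_\sigma=\bigotimes v_i^{\otimes m_i}$. The letters $U,U'$ denote
finite-dimensional $\g$-modules. All $\p$-modules are semisimple over $\g_0$.

We write $G$ for the simply connected complex group with Lie algebra $\g$, and
$P=G_0P_+$ for its parabolic subgroup. The action of $\p$ on $A$ integrates to $P$.
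The group $P'=[P,P]$ is the common kernel of the characters of $P$. For a
$P$-module $F$, $H^j(F)$ is the cohomology of the bundle $G\times_PF$ on $G/P$. The
bundle induced by $\C_{-\varpi}$ is ample, and
$\Hom_P(U,F)=\Hom_G(U,H^0(F))$.

\section{The construction of the new invariants.}

\begin{definition}
A tractor of type $U$ and weight $\lambda$ is a $\p$-homomorphism
$\Phi:U\otimes\C_\lambda\to A_q$. Its values are called its components.
\end{definition}

Thus a tractor is a natural section of a weighted tractor bundle, and an invariant
operator is a tractor of trivial type. The curvature is a tractor of type
$\Lambda^2\g\otimes\g^*$ and weight $0$. Evaluation at $v_i$ is a tractor
$X_i:V_i^*\otimes\C_{\varpi_i}\to\C\subset A$. Tractors can be multiplied; types
are then tensored and weights are added. We write $X^\sigma=\prod X_i^{m_i}$. The
{\it fundamental derivative} $\cD\Phi(\xi\otimes y)=L_\xi\Phi(y)$ is a tractor of
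type $\g\otimes U$, with the same weight as $\Phi$.

\subsection{The curved Casimir operator.}

Let $F$ be a finite-dimensional $\p$-module. For a linear map
$\Phi:F\otimes U\to C^\infty(\cG)$ put
$$(\nabla_\xi\Phi)(v\otimes y)=L_\xi\Phi(v\otimes y)-\Phi(v\otimes\xi y),
\qquad \cC=\sum_a\nabla_{e_a}\nabla_{e^a},$$
where $e_a,e^a$ are dual bases of $\g$ for the Killing form. For $\eta\in\p$ we
have $[\nabla_\eta,\nabla_\xi]=\nabla_{[\eta,\xi]}$, so $\cC$ commutes with
$\nabla_\eta$. The map $\Phi$ is a $\p$-homomorphism exactly when
$(\nabla_\eta\Phi)(v\otimes y)=\Phi(\eta v\otimes y)$ for all $\eta\in\p$. In that
case $\cC\Phi$ is again a $\p$-homomorphism.

Let $Y_a\in\g_-$ and $Z^a\in\p_+$ be dual bases. Commuting $\nabla_{Z^a}$ to the
right gives
\begin{equation}\label{cas}
(\cC\Phi)(v\otimes y)=c(\mu)\,\Phi(v\otimes y)
+2\sum_a(\nabla_{Y_a}\Phi)(Z^av\otimes y)
\end{equation}
whenever $v$ lies in an irreducible $\g_0$-submodule of highest weight $\mu$. We
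will use the following consequence repeatedly.

\medskip
$(*)$ {\it Let $F'\subset F''\subset F$ be submodules, with $F''/F'$ irreducible of
highest weight $\mu$. If $\Phi$ vanishes on $F'\otimes U$, then
$(\cC-c(\mu))\Phi$ vanishes on $F''\otimes U$.}
\medskip

Now let $\Phi$ be a tractor of type $V_i^*\otimes U$ and weight
$\lambda+\varpi_i$. Take $F=V_i^*\otimes\C_{\lambda+\varpi_i}$. Evaluation at $v_i$
maps $F$ onto $\C_\lambda$. The composition factors of the kernel have highest
weights $\lambda+\gamma$, where $\gamma$ runs through a finite list $\Gamma_i$
independent of $\lambda$. Each $\gamma$ equals $\varpi_i+\mu$ for a weight
$\mu\ne-\varpi_i$ of $V_i^*$, so it is a sum of positive roots which involves
$\alpha_i$. By $(*)$ there is a unique tractor $D_i\Phi$, of type $U$ and weight
$\lambda$, with
$$X_i\,D_i\Phi=\prod_{\gamma\in\Gamma_i}\big(\cC-c(\lambda+\gamma)\big)\Phi .$$

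\begin{lemma}\label{descent}
If $\Psi$ is a tractor of weight $\lambda$, then
\begin{equation}\label{DX}
D_i(X_i\Psi)=\prod_{\gamma\in\Gamma_i}\big(c(\lambda)-c(\lambda+\gamma)\big)\Psi .
\end{equation}
The constant is non-zero if $\lambda\ge-\varpi$, and also if
$\lambda+\varpi_i\le-\delta$.
\end{lemma}

{\it Proof:} By (\ref{cas}), $\cC(X_i\Psi)=c(\lambda)X_i\Psi$, which gives
(\ref{DX}). If $\lambda\ge-\varpi$ then $\lambda+\rho$ is dominant, so
$c(\lambda+\gamma)-c(\lambda)=2\langle\lambda+\rho,\gamma\rangle+|\gamma|^2>0$.

Suppose $\lambda+\varpi_i=-\delta-\sigma$ with $\sigma\ge0$. By (\ref{w0}),
$$c(\lambda+\varpi_i+\mu)=|\sigma+\rho-w_0\mu|^2-|\rho|^2 .$$
Here $-w_0\mu$ is a weight of $V_i$, and $\sigma+\rho$ is strictly dominant. So the
right hand side is largest when $\mu=-\varpi_i$, and only then. $\Box$
\newline

The next lemma is a tool for the proofs.

\begin{lemma}\label{extend}
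Let $F'\subset F$ be an irreducible submodule of highest weight $\mu_0$. Suppose
that $c(\mu)\ne c(\mu_0)$ for the highest weight $\mu$ of each composition factor
of $F/F'$. Then every $\p$-homomorphism $\phi:F'\otimes U\to A$ extends to
$F\otimes U$. The values of the extension are linear combinations of iterated
derivatives of the values of $\phi$.
\end{lemma}

{\it Proof:} Locally on $\cG$ there is a smooth equivariant extension $\Phi_0$:
extend $\phi$ linearly along a local section, and then along the fibres by
equivariance. Put
$$\Phi=\prod_\mu\frac{\cC-c(\mu)}{c(\mu_0)-c(\mu)}\,\Phi_0,$$
the product being over a composition series of $F/F'$. By (\ref{cas}), $\Phi$
extends $\phi$, and $(\cC-c(\mu_0))\Phi_0$ vanishes on $F'\otimes U$. Hence
$\cC\Phi=c(\mu_0)\Phi$, by $(*)$. For $v$ in an irreducible summand, of highest
weight $\mu$, of a $\g_0$-complement of $F'$, this equation reads
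$$(c(\mu_0)-c(\mu))\,\Phi(v\otimes y)=2\sum_a(\nabla_{Y_a}\Phi)(Z^av\otimes y).$$
By downward induction on the eigenvalue of $E$ on $v$, it expresses $\Phi$ through
$\phi$ by a universal formula of the stated form. $\Box$

\subsection{Weyl invariants and Casimir invariants.}

\begin{definition}
The Weyl tractors are those obtained from $1,\kappa,f,X_1,\dots,X_r$ by finitely
many of the following operations: $\cD$, the $D_i$, products, direct sums, and
composition with $\g$-homomorphisms $U'\to U$. A Weyl tractor of trivial type is a
Weyl operator, or a Weyl invariant if $q=0$.
\end{definition}

Weyl operators are invariant by construction. The only algebraic input is the
invariant theory of the {\it semisimple} algebra $\g$.

For theorem \ref{ahs} we need a second construction. Let $\g$ be simple and
$|1|$-graded, so that $r=1$. Let $A^<$ be the span of the monomials of degree less
than $n+k$ in the functions (\ref{gens}). Fix $t$. For $m\ge1$, let $S_m$ be the
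set of values $c(\mu)$, where $\mu$ is the highest weight of a $\g_0$-submodule of
$A^<$ and $\mu+t\varpi$ is a sum of $m$ roots of $\p_+$. Put
$$\Pi_t=\prod_{m\ge1}\ \prod_{c\in S_m}(\cC-c),\qquad\text{where }
\cC=\sum_a L_{e_a}L_{e^a}.$$
This is a finite product. Let $I_0\in A^<$ span a $\g_0$-module $\C_{-t\varpi}$,
and let $F$ be the $\p$-module it generates. Applying $(*)$ to the inclusion
$F\to A$, one eigenvalue of $E$ at a time, we find that $\Pi_t$ kills $\p_+F$. So
$\Pi_tI_0$ is a scalar invariant. We call it a {\it Casimir invariant}. Here the
input is the invariant theory of the reductive algebra $\g_0$.

\subsection{Features and Examples.}

In conformal geometry $V_1$ is the standard representation and $X_1$ is the
canonical tractor $X$. Densities of weight $w\varpi$ are the sections of $E[w]$.
The list $\Gamma_1$ has two elements, and the constant in (\ref{DX}) is a non-zero
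multiple of $(n+w)(n+2w+2)$. This is the familiar constant for the divergence
formed with Thomas's operator $D$; compare \cite{BEG}, \cite{A}.

For the $|1|$-graded geometries the numbers $n$ and $k$ are as follows.
\begin{center}
\begin{tabular}{l|c|c}
geometry & $n$ & $k$\\ \hline
projective & $n$ & $n+1$\\
conformal & $n$ & $n$\\
almost Grassmannian & $m_1m_2$ & $m_1+m_2$\\
almost quaternionic & $4m$ & $2m+2$\\
almost Lagrangian & $m(m+1)/2$ & $m+1$\\
almost spinorial & $m(m-1)/2$ & $2m-2$\\
$E_6$ & $16$ & $12$\\
$E_7$ & $27$ & $18$
\end{tabular}
\end{center}

\section{The completeness Results.}

The first theorem holds for every parabolic geometry, and it has no restriction on
the degree.

\begin{theorem}\label{generic}
Let $q\ge1$, and suppose that $c(\lambda+\gamma)\ne c(\lambda)$ for all
$\lambda\in\chi+\Lambda$ and all $\gamma\in\Gamma_1\cup\dots\cup\Gamma_r$. Then
every invariant operator in $A_q$ is a Weyl operator.
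\end{theorem}

The hypothesis excludes only a locally finite union of hyperplanes of weights
$\lambda_0$. It always excludes $\chi=0$, which is the case of scalar invariants.
The next three theorems cover that case.

\begin{theorem}\label{order}
Let the parabolic be maximal. For each $K$ there is a number $t_K$ such that every
scalar invariant of order at most $K$ and weight $-t\varpi$, $t\ge t_K$, is a Weyl
invariant. In particular, all sufficiently high powers of any scalar invariant are
Weyl invariants.
\end{theorem}

We say that our class has {\it free jets} if $A$ is a polynomial ring on
eigenvectors of $E$ lying in $\fa$. The following is proven in the appendix.

\begin{lemma}\label{free}
If $\g$ is simple and $|1|$-graded, the class of all normal geometries has free
jets.
\end{lemma}

\begin{theorem}\label{degree}
Let the parabolic be maximal, and let the class have free jets. Then for every real
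$\lambda_0$ and every $q\ge0$, each invariant operator of degree at least $n+k$ is
a Weyl operator.
\end{theorem}

\begin{theorem}\label{ahs}
Let $\g$ be simple and $|1|$-graded, and consider all normal geometries. Every
scalar invariant of weight $-t\varpi$ with $t\ge 2n+4k$ is the sum of a Weyl
invariant and a Casimir invariant. The remaining scalar invariants span a
finite-dimensional space.
\end{theorem}

We turn to the geometric question. Let $\g_{-1}^i$ be the irreducible summand of
$\g_{-1}$ with highest weight $-\alpha_i$. Let $\fa_i\subset A$ be the ideal
generated by the functions (\ref{gens}) with $\eta\in\g_{-1}^i$, and put
$\fb=\fa_1\cdots\fa_r$. We will see that $\sum\fa_i=\fa$; so $\fb=\fa$ when the
parabolic is maximal. For a point $u\in\cG$ and a finite-dimensional submodule
$F\subset A$, evaluation at $u$ is a vector $u_F\in F^*$. It is a finite part of
the jet of the geometry at $u$.

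\begin{theorem}\label{null}
(a) For any parabolic geometry and any point $u$, the following are equivalent:
\begin{enumerate}
\item All scalar invariants in $\fb$ vanish at $u$.
\item For each finite-dimensional submodule $F\subset\fb$ there is a one-parameter
subgroup $\tau:\C^*\to P'$ with $\tau(s)u_F\to0$ as $s\to0$.
\end{enumerate}
(b) Let the parabolic be maximal. All Weyl invariants take the same values at two
points $u,u'$ if and only if the closures of $P'u_F$ and $P'u'_F$ meet for every
finite-dimensional submodule $F\subset A$.
\end{theorem}

\begin{theorem}\label{rankone}
Let the real form of $\g$ be $\mathfrak{so}(n+1,1)$ with $n\ge3$,
$\mathfrak{su}(m+1,1)$ or $\mathfrak{sp}(m+1,1)$ with $m\ge1$, or the rank one form
of $F_4$. Suppose that all scalar invariants take the same values at $u\in\cG$ and
$u'\in\cG'$. Then there is an element $p$ of the connected real group with
complexified Lie algebra $[\p,\p]$ such that $a(up)=a(u')$ for all $a\in A$. If the
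geometries are real-analytic, there is a local isomorphism taking $up$ to $u'$.
\end{theorem}

For example, let $g,g'$ be real-analytic Riemannian metrics on oriented
$n$-manifolds, $n\ge3$. Their scalar conformal invariants at two points $x,x'$
agree if and only if some local orientation-preserving conformal map sends $x$ to
$x'$ and is isometric at $x$.

\section{Proof of theorems \ref{generic} and \ref{order}.}

{\it Outline of the ideas:} We show first that any tractor becomes a Weyl tractor
after multiplication by enough factors $X_i$. Lemma \ref{descent} removes these
factors down to the weight $-\varpi$, and it removes them again below the weight
$-\delta$. To pass from $-\varpi$ to $-\delta$ we use products of tractors of
weight $-\varpi_i$, which we construct in subsection \ref{blocks}.

\subsection{Multiplication by $X$.}

\begin{lemma}\label{lift}
Let $\Phi:U\otimes\C_\mu\to N$ be a surjective $\p$-homomorphism with kernel $R$.
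Let $\sigma\in\Lambda$, $\sigma\ge0$, and suppose
$H^1(R\otimes\C_{-\mu-\sigma})=0$. Then every $\p$-homomorphism
$\Psi:U'\otimes\C_{\mu+\sigma}\to N$ has the form $(X^\sigma\Phi)\circ h$, for a
$\g$-homomorphism $h:U'\to V_\sigma^*\otimes U$.
\end{lemma}

{\it Proof:} The map
$H^0(U\otimes\C_{-\sigma})\to H^0(N\otimes\C_{-\mu-\sigma})$ is onto. Since $G$ is
reductive, $\Psi$ lifts to a $\p$-homomorphism $U'\otimes\C_\sigma\to U$. Such a
map is a highest vector of weight $\sigma$ in $\Hom(U',U)$. It is therefore the
image of $v_\sigma$ under a $\g$-homomorphism $V_\sigma\to\Hom(U',U)$, and this
homomorphism is $h$. $\Box$

\begin{proposition}\label{weak}
Let $\Psi$ be a tractor with values in $A_q$. Then $X^{m\varpi}\Psi$ is a Weyl
tractor for all large $m$. If the weight of $\Psi$ is real and at least $-\varpi$,
then $\Psi$ is a Weyl tractor.
\end{proposition}

{\it Proof:} We may assume $\Psi\ne0$. Its weight $\lambda$ then lies in
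$\chi+\Lambda$. Its components lie in the image $N$ of a Weyl tractor $\Phi$ of
weight $\chi$, namely a direct sum of products of tractors $\cD^j\kappa$ and
$\cD^jf$. Let $R$ be the kernel of $\Phi$. For large $m$ we have
$\lambda+m\varpi-\chi\ge0$, and $H^1(R\otimes\C_{-\lambda-m\varpi})=0$ by Serre's
vanishing theorem. Lemma \ref{lift}, applied to $X^{m\varpi}\Psi$, gives the first
claim. For the second, remove the factors $X_i$ one at a time by Lemma
\ref{descent}. $\Box$
\newline

{\it Proof of theorem \ref{generic}:} Let $I\ne0$ be an invariant operator. By
Proposition \ref{weak}, $X^{m\varpi}I$ is a Weyl tractor for large $m$. We remove
the factors $X_i$ by (\ref{DX}). All weights that occur lie in $\chi+\Lambda$, so
no constant vanishes. $\Box$

\subsection{Tractors of weight $-\varpi_i$.}\label{blocks}

\begin{proposition}\label{block}
The ideal $\fa_i$ is spanned by components of tractors of weight $-\varpi_i$ with
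values in $\fa_i$. Moreover $\fa=\fa_1+\dots+\fa_r$.
\end{proposition}

{\it Proof:} Regard $\g_{-1}^i$ as a submodule of $\g/\p$. For fixed $j$, the
functions (\ref{gens}) with $\eta\in\g_{-1}^i$ form a $\p$-homomorphism
$\g_{-1}^i\otimes U\to\fa_i$, where $U=\g^{\otimes(j+1)}\otimes\g^*$. The map
$\eta\mapsto\eta v_i$ embeds $\g_{-1}^i$ in
$$F=(V_i/\C v_i)\otimes\C_{-\varpi_i}.$$
Its highest weight is $-\alpha_i$, and $c(-\alpha_i)=0$. The other composition
factors of $F$ have highest weights $\mu-\varpi_i$, where $\mu$ is a weight of
$V_i$ different from $\varpi_i$ and $\varpi_i-\alpha_i$. For these,
$$c(\mu-\varpi_i)=-2\langle\rho-\varpi_i,\varpi_i-\mu\rangle
+|\mu|^2-|\varpi_i|^2<0.$$
Indeed $|\mu|\le|\varpi_i|$, and $\varpi_i-\mu$ involves a simple root other than
$\alpha_i$.

Lemma \ref{extend} therefore extends our homomorphism to $F\otimes U$. The
extension has values in $\fa_i$, since $\fa_i$ is stable under all $L_\xi$. It is a
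tractor of type $V_i\otimes U$ and weight $-\varpi_i$. The components of these
tractors generate $\fa_i$ as an ideal. Every element of $A$ is a component of a
tractor of weight $0$, so taking products proves the first claim.

The Jacobi identity for (\ref{comm}) is the Bianchi identity
$$\sum_{\rm cyclic}\Big(L_\xi\kappa(\eta,\zeta)+[\xi,\kappa(\eta,\zeta)]
+\kappa\big(\xi,[\eta,\zeta]-\kappa(\eta,\zeta)\big)\Big)=0.$$
Suppose that $\kappa(\xi,\cdot)$ and $\kappa(\eta,\cdot)$ have their components in
$\sum\fa_i$. Then so does every term above except $\kappa(\zeta,[\xi,\eta])$, and
hence so does that term. Since $\g_{-1}$ generates $\g_-$, we conclude that
$\sum\fa_i=\fa$. $\Box$
\newline

{\it Proof of theorem \ref{order}:} By Proposition \ref{block} there is a tractor
$b:U\otimes\C_{-\varpi}\to\fa$ whose image contains the functions (\ref{gens}) with
$j\le K$. It is a Weyl tractor, by Proposition \ref{weak}. Let $B$ be the algebra
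generated by its components, and put $\mathfrak m=B\cap\fa$. The product $b^d$
induces a surjection
$$S^dU\otimes\C_{-d\varpi}\longrightarrow\mathfrak m^d/\mathfrak m^{d+1}.$$
Write its kernel as $R_d\otimes\C_{-d\varpi}$. Then $\bigoplus R_d$ is a $P$-stable
graded ideal of $S(U)$. It defines a coherent sheaf $\mathcal R$ on
$G/P\times\operatorname{Proj}S(U)$. For large $d$, the direct image of
$\mathcal R(0,d)$ on $G/P$ is $G\times_PR_d$, and the higher direct images vanish.
Since $\mathcal O(1,1)$ is ample, there is a $d_1\ge k$ such that
$$H^1(R_d\otimes\C_{(k-d)\varpi})=H^1(\mathcal R(d-k,d))=0
\qquad\text{for }d\ge d_1.$$

Let $\Psi$ be a tractor of weight $-\delta=-k\varpi$ with values in
$\mathfrak m^d$, $d\ge d_1$. By Lemma \ref{lift}, it agrees modulo
$\mathfrak m^{d+1}$ with a Weyl tractor $(X^{(d-k)\varpi}b^d)\circ h$. We subtract
this tractor and repeat. The process stops, because only finitely many eigenvalues
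of $E$ are involved. So $\Psi$ is a Weyl tractor.

Finally, let $I$ have order at most $K$ and weight $-t\varpi$. Then $I\in B$. The
space $B/\mathfrak m^{d_1}$ is finite-dimensional, so for large $t$ we have
$I\in\mathfrak m^{d_1}$ and $t\ge k$. Thus $X^{(t-k)\varpi}I$ is a Weyl tractor. By
the second case of Lemma \ref{descent}, so is $I$. $\Box$

\section{Proof of theorems \ref{degree} and \ref{ahs}.}

{\it Outline:} The bound $d_1$ above depends on the order. We now replace Serre's
theorem by a vanishing theorem that holds uniformly at weights at least $-\varpi$.
The Koszul complex carries this vanishing down to lower weights, at the cost of one
degree for each step. Throughout this section $r=1$ and $\lambda_0$ is real.

\subsection{A vanishing lemma.}

For a $\p$-module $N$ and a real number $w$, let $H^j_w(U,N)$ be the
$\C_{w\varpi}$-isotypic part of the Lie algebra cohomology
$H^j(\p_+,U^*\otimes N)$. Then $H^0_w(U,N)=\Hom_\p(U\otimes\C_{w\varpi},N)$. These
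groups vanish for $j>n$, they commute with direct sums in $N$, and they form long
exact sequences. We call $N$ {\it $w$-acyclic} if $H^j_w(U,N)=0$ for all $j\ge1$
and all $U$.

\begin{lemma}\label{acyclic}
If $w\ge-1$, then $\gr_d$ and $\fa^dA_q$ are $w$-acyclic for all $d$.
\end{lemma}

{\it Proof:} Put $\lambda=w\varpi$ and $N=U^*\otimes\gr_d$. This is a $\g$-module
on which $E$ has finite-dimensional eigenspaces and eigenvalues bounded above. So
$N$ is the direct sum of the generalized eigenspaces of the Casimir element of
$\g$. By the theorem of Casselman and Osborne \cite{CO}, the Casimir element acts
by $c(\lambda)$ on the $\C_\lambda$-isotypic part of $H^j(\p_+,N)$. Hence only the
generalized eigenspace $N'$ for $c(\lambda)$ contributes.

A non-zero cochain of weight $\lambda$ and degree $j\ge1$ requires $N'$ to have a
weight $\lambda+\gamma$, with $\gamma$ a non-empty sum of positive roots. After
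applying raising operators, we may assume that this is the weight of a highest
vector. Then $c(\lambda+\gamma)=c(\lambda)$. This is impossible, since
$\lambda+\rho$ is dominant. So $\gr_d$ is $w$-acyclic.

The cochains which compute $H^j_w(U,\fa^dA_q)$ involve finitely many eigenspaces of
$E$. We may therefore replace $\fa^dA_q$ by $\fa^dA_q/\fa^{d'}A_q$ with $d'$ large.
This module has a finite filtration with $w$-acyclic quotients. $\Box$

\subsection{The Koszul complex.}

Assume that the class has free jets, and put $W=\fa/\fa^2$. The symmetrized
derivatives $L_{Y_{(a_1}}\cdots L_{Y_{a_j)}}f$ are the Taylor coefficients of $f$
in exponential coordinates, so they can be prescribed freely at a point. By
(\ref{comm}), their products span $A_q$ over $A$. Hence $A_q$ is a free $A$-module,
and multiplication gives
\begin{equation}\label{sym}
\gr_d\cong S^dW\otimes\gr_0 .
\end{equation}

\begin{proposition}\label{koszul}
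Suppose that $w\ge-1$ or that $d+w\ge n-1$. Then $\gr_d$ is $w$-acyclic, and every
$\p$-homomorphism $U\otimes\C_{w\varpi}\to\gr_d$ is induced by a Weyl tractor with
values in $\fa^dA_q$.
\end{proposition}

{\it Proof:} Let $w\ge-1$. The first claim is Lemma \ref{acyclic}. Since
$\fa^{d+1}A_q$ is $w$-acyclic, the homomorphism lifts to a tractor with values in
$\fa^dA_q$. This is a Weyl tractor by Proposition \ref{weak}.

Now let $w<-1$, so that $d\ge n+1$. We argue by induction on the integer part of
$-w$. By Proposition \ref{block} there is a surjection
$b:H\otimes\C_{-\varpi}\to W$, where $H$ is a direct sum of finite-dimensional
$\g$-modules. On each summand, $b$ is induced by a tractor with values in $\fa$,
which is a Weyl tractor by Proposition \ref{weak}. Consider the Koszul complex of
$b$, tensored with $\gr_0$. By (\ref{sym}) its terms are
$$K_i=\Lambda^iH\otimes\C_{-i\varpi}\otimes\gr_{d-i},\qquad 0\le i\le d.$$
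It is exact at $K_0,\dots,K_{d-1}$. To see this, write
$H\otimes\C_{-\varpi}=W\oplus\ker b$ as a vector space; the only homology is then
$\Lambda^d(\ker b)\otimes\gr_0$, at $K_d$.

For $i\ge1$ the pair $(d-i,w+i)$ satisfies our hypothesis. So $\gr_{d-i}$ is
$(w+i)$-acyclic, by induction or by the first case. It follows that $K_i$ is
$w$-acyclic. Put $Z_0=K_0=\gr_d$ and $Z_i=\ker(K_i\to K_{i-1})$. The exact
sequences $0\to Z_i\to K_i\to Z_{i-1}\to0$, for $1\le i\le n+1$, give
$$H^j_w(U,Z_0)\cong H^{j+n}_w(U,Z_n)=0\quad(j\ge1),\qquad
H^1_w(U,Z_1)\cong H^{n+1}_w(U,Z_{n+1})=0.$$

The first equality says that $\gr_d$ is $w$-acyclic. The second says that every
$\p$-homomorphism $U\otimes\C_{w\varpi}\to\gr_d$ lifts to $K_1$. The lift has values
in $H_0\otimes\C_{-\varpi}\otimes\gr_{d-1}$, for a finite-dimensional submodule
$H_0\subset H$. It is thus a $\p$-homomorphism
$$\psi:H_0^*\otimes U\otimes\C_{(w+1)\varpi}\longrightarrow\gr_{d-1}.$$
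By induction, $\psi$ is induced by a Weyl tractor with values in $\fa^{d-1}A_q$.
The original homomorphism is the product $b\psi$, composed with the canonical map
$U\to H_0\otimes H_0^*\otimes U$. $\Box$
\newline

{\it Proof of theorem \ref{degree}:} Let $\Psi$ be a tractor of weight $w\varpi$,
$w>-k-1$, with values in $\fa^dA_q$, $d\ge n+k$. Then $d+w\ge n-1$. By Proposition
\ref{koszul} we can subtract a Weyl tractor from $\Psi$ so as to raise $d$ by one.
This process stops, so $\Psi$ is a Weyl tractor.

Now let $I$ be an invariant operator of degree at least $n+k$. Its weight is real.
If it exceeds $-(k+1)\varpi$, we are done. Otherwise choose $m$ so that
$X^{m\varpi}I$ has weight $w\varpi$ with $-k-1<w\le-k$. Then $X^{m\varpi}I$ is a
Weyl tractor. By the second case of Lemma \ref{descent}, so is $I$. $\Box$

\subsection{Proof of theorem \ref{ahs}.}

We rescale the inner product so that the long root $\alpha_1$ has
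$|\alpha_1|^2=2$. This only multiplies $\cC$ and $c$ by a constant. For roots
$\beta,\beta'$ of $\p_+$ and any root $\gamma$, we then have
$$\langle\varpi,\beta\rangle=1,\qquad\langle\beta,\beta'\rangle\ge0,\qquad
\langle\beta,\gamma\rangle\le2,\qquad\langle2\rho,\beta\rangle<2k.$$
The second inequality holds because $\beta+\beta'$ is not a root. For the last,
(\ref{w0}) gives
$\langle2\rho,\beta\rangle+\langle2\rho,w_0\beta\rangle=2k$, and $w_0\beta$ is a
positive root.

The functions (\ref{gens}) are spanned by those with
$\xi_i,\eta,\zeta\in\g_{-1}$. So every weight $\mu$ of $A^<$ is a sum of negatives
of roots of $\p_+$ and of fewer than $n+k$ other roots. Hence
$\langle\beta,\mu\rangle\le2(n+k)$. If $\mu=-t\varpi+\sigma$, where $\sigma$ is a
sum of $m\ge1$ roots of $\p_+$, then
$$c(-t\varpi)-c(\mu)=\langle\sigma,\,t\varpi-\mu-2\rho\rangle>m(t-2n-4k)\ge0.$$
Thus $\Pi_t$ multiplies the scalar invariants of weight $-t\varpi$ by a non-zero
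constant $c_t$.

Let $I$ be such an invariant. Since $A=A^<+\fa^{n+k}$, we can write $I=I_0+I_1$,
where $I_0\in A^<$ and $I_1\in\fa^{n+k}$ both transform under $\g_0$ by the
character $-t\varpi$. Then $c_tI=\Pi_tI_0+\Pi_tI_1$. The first term is a Casimir
invariant. So the second is also an invariant, and it lies in $\fa^{n+k}$. By Lemma
\ref{free} and theorem \ref{degree} it is a Weyl invariant. The last claim of the
theorem holds because the eigenspaces of $E$ are finite-dimensional. $\Box$

\section{Proof of theorems \ref{null} and \ref{rankone}.}

{\it Outline:} We attach to $u$ a vector in a representation of the reductive group
$G$, whose $G$-invariants are scalar invariants. If they all vanish, the classical
criterion gives a one-parameter subgroup of $G$. By including many derivatives in
the vector, we force this subgroup to be close to one in $P'$.

We use two facts about a complex reductive group acting linearly \cite{MFK}. If all
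homogeneous invariants of positive degree vanish at a vector, then some
one-parameter subgroup drives it to $0$. If all invariants agree at two vectors,
then the closures of their orbits meet.

\subsection{Proof of theorem \ref{null}(a).}

A scalar invariant is fixed by $P'$, so (2) implies (1). Assume (1), and let
$F\subset\fb$ be a finite-dimensional submodule. By Proposition \ref{block}, $F$
lies in the image of a tractor of weight $-\varpi$ with values in $\fb$. Let
$\Phi$, of type $U$, be the $N$-th power of this tractor, where $N\varpi\ge\delta$.
Let $\phi\in U^*$ be its value at $u$.

Any tractor of weight $\lambda=-\delta-\sigma$, $\sigma\ge0$, satisfies the
hypothesis of Lemma \ref{extend} for the inclusion
$\C_\lambda\subset V_i\otimes\C_{\lambda-\varpi_i}$. Indeed, the other composition
factors have highest weights $\lambda-\varpi_i+\mu$, with $\mu\ne\varpi_i$ a weight
of $V_i$. By (\ref{w0}),
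$$c(\lambda-\varpi_i+\mu)=|\sigma+\rho+\varpi_i-w_0\mu|^2-|\rho|^2
>|\sigma+\rho|^2-|\rho|^2=c(\lambda).$$
Applying the lemma repeatedly, we obtain for each $j$ a tractor $\Theta$ of type
$V_{j\varpi}\otimes U$, with values in $\fb$, such that
$\Theta(v_{j\varpi}\otimes y)=\Phi(y)$. Let $\theta$ be its value at $u$, and put
$$z=(v_1,\dots,v_r,\theta)\in V_1\oplus\dots\oplus V_r\oplus
(V_{j\varpi}\otimes U)^*.$$

Consider a $G$-invariant polynomial of positive degree on this space, homogeneous
in each summand. If it involves the last summand, then substituting
$(v_1,\dots,v_r,\Theta)$ gives a scalar invariant in $\fb$. So it vanishes at $z$.
If not, it vanishes at $z$ because the flow of $E$ drives $(v_1,\dots,v_r)$ to $0$.
Hence a one-parameter subgroup $\tau_1$ of $G$ drives $z$ to $0$.

This property is preserved when we conjugate $\tau_1$ inside the parabolic subgroup
that it defines. That subgroup shares a maximal torus $T$ with $P$, so we may
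assume that $\tau_1$ lies in $T$. We now write one-parameter subgroups of $T$
additively. Each $v_i$ is an eigenvector of $\tau_1$, with a weight $a_i>0$. The
vector $\phi$ is the contraction of $\theta$ with $v_{j\varpi}$. Therefore all
$\tau_1$-weights which occur in $\phi$ exceed $j\sum a_i$.

Let $e_1,\dots,e_r$ be the rational one-parameter subgroups of the centre of the
Levi subgroup containing $T$ that are dual to $\varpi_1,\dots,\varpi_r$. Their
weights on $U^*$ are bounded in absolute value by a constant $C$. This constant
does not depend on $j$ or $T$, since all Levi subgroups of $P$ are conjugate. Take
$j>C$, and let $\tau$ be a positive integral multiple of $\tau_1-\sum a_ie_i$. Then
$\tau$ is annihilated by all characters of $P$, so it lies in $P'$. All
$\tau$-weights in $\phi$ are positive, so $\tau(s)\phi\to0$.

For $a\in F$, the power $a^N$ is a component of $\Phi$. Hence the value of
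$\tau(s)u_F$ on $a$ tends to $0$. $\Box$

\subsection{Normalization by an invariant.}

\begin{lemma}\label{slice}
Let $J$ be a scalar invariant whose weight $\nu$ corresponds, under the Killing
form, to a non-zero multiple of $E$. Let $u,u'$ be points at which all scalar
invariants agree, with $J(u)\ne0$. Then there are $P_+$-translates $x,x'$ of the
evaluation maps $A\to\C$ at $u,u'$ which agree on all $[\g_0,\g_0]$-invariant
elements of $A$. If $J$ is real-valued, the translations are by real elements.
\end{lemma}

{\it Proof:} For an algebra homomorphism $x:A\to\C$ with $x(J)\ne0$, let
$\ell(x)\in\g^*\cong\g$ be the functional $\xi\mapsto x(L_\xi J)/x(J)$. It
restricts to $\nu$ on $\p$, so it lies in $\nu+\p_+$. The map $\ell$ is
$P$-equivariant. Since $\operatorname{ad}E$ is invertible on $\p_+$, the orbit map
$P_+\to\nu+\p_+$ through $\nu$ is an isomorphism of varieties. So there is a unique
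$p(x)\in P_+$ with $\ell(p(x)x)=\nu$. It is polynomial in $\ell(x)$, and it is real
when $\ell(x)$ is real.

For $a\in A$ put $a^\sharp(x)=(p(x)x)(a)$. This is a $P_+$-invariant function, given
by an element of $A[1/J]$, and the map $a\mapsto a^\sharp$ commutes with $G_0$. If
$a$ spans a one-dimensional $\g_0$-module, then $J^ma^\sharp$ is a scalar invariant
for large $m$. Hence $a^\sharp(u)=a^\sharp(u')$. Such elements $a$ span the
$[\g_0,\g_0]$-invariants of $A$. $\Box$
\newline

{\it Proof of theorem \ref{null}(b):} If the closures meet for all $F$, then all
scalar invariants agree at $u$ and $u'$. Conversely, suppose that the Weyl
invariants agree. For a scalar invariant $I$, both $I^m$ and $I^{m+1}$ are Weyl
invariants when $m$ is large, by theorem \ref{order}. So $I(u)=I(u')$.

If all invariants in $\fa$ vanish at $u$, then by part (a) both closures contain
the restriction to $F$ of the projection $A=\C\oplus\fa\to\C$. Otherwise Lemma
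\ref{slice} applies. The invariants of the reductive group $[G_0,G_0]\subset P'$ on
$F^*$ then agree at the restrictions of $x$ and $x'$. So the closures of their
orbits meet. $\Box$

\subsection{Proof of theorem \ref{rankone}.}

In all these cases the real form of $[\g_0,\g_0]$ is compact. The centre of the
real form of $\g_0$ is the sum of $\mathbb RE$ and a compact part. We have $r=1$,
except for $\mathfrak{su}(m+1,1)$. There $r=2$, and complex conjugation exchanges
$\fa_1$ and $\fa_2$.

Suppose that some element of $\fa$ is non-zero at $u$. We claim that some scalar
invariant in $\fb$ is non-zero at $u$. Since $\fa=\sum\fa_i$, each $\fa_i$ contains
an element that is non-zero at $u$, and hence so does $\fb$. Let $e$ be the largest
eigenvalue of $E$ on $\fb$ whose eigenspace does not vanish at $u$. Let $F$ be the
sum of the eigenspaces of $\fb$ with eigenvalues at least $e$. This is a
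finite-dimensional submodule, stable under conjugation.

The vector $u_F$ is real and non-zero. It is fixed by $P_+$, because $\p_+$ raises
the eigenvalues of $E$. So its $P'$-orbit is its $[G_0,G_0]$-orbit. By compactness,
$F^*$ carries a $[G_0,G_0]$-invariant quadratic form which is positive on real
vectors. Thus $u_F$ cannot be driven to $0$, and theorem \ref{null}(a) proves the
claim.

It follows that if $\fa$ vanishes at one of $u,u'$, then it vanishes at both, and
we may take $p=1$. Otherwise there is a scalar invariant $I\in\fa$ with
$I(u)\ne0$. Put $J=I\bar I$. Its weight is real on the real form of $\g_0$, so it
vanishes on the compact part of the centre. It is negative on $E$. Hence Lemma
\ref{slice} applies, with real translations. After moving $u$ and $u'$, we may
assume that all $[\g_0,\g_0]$-invariant elements of $A$ agree at these two points.

Let $K_0$ be the connected compact group whose Lie algebra is the real form of
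$[\g_0,\g_0]$. Polynomial invariants separate the orbits of a compact group on a
real vector space. So for each finite-dimensional, conjugation-stable submodule
$F\subset A$, the set of elements of $K_0$ that carry $u_F$ to $u'_F$ is non-empty
and closed. These sets decrease as $F$ grows, so they have a common element. This
gives $p$.

For real-analytic geometries, (\ref{radial}) below shows that the two Cartan
connections coincide in the exponential coordinates at $up$ and $u'$. $\Box$

\section{Appendix: Proof of Lemma \ref{free}.}

We first recall exponential coordinates, for an arbitrary grading. Given
$u\in\cG$, consider the section $Y\mapsto\exp(L_Y)u$, for real $Y\in\g_-$ near $0$.
Let $y(s)$ be the value of the pull-back of $\omega$ at the point $sY$, on the
vector $sY'$. The structure equation gives
\begin{equation}\label{radial}
\frac{dy}{ds}=Y'-[Y,y]+\kappa(Y,y),\qquad y(0)=0,
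\end{equation}
where $\kappa$ is evaluated at $\exp(sL_Y)u$. The derivatives of $\kappa$ at $s=0$
are $L_Y^j\kappa(u)$. So each Taylor coefficient of the pull-back differs from its
flat value by a fixed element of $\fa$, evaluated at $u$.

Now let $\g$ be $|1|$-graded. A Cartan connection, pulled back by a local section,
is a form $(\theta,\gamma\circ\theta,\varrho\circ\theta)$ near $0\in\g_{-1}$. Here
$\theta$ is a coframe, and $\gamma,\varrho$ are functions with values in
$\g_{-1}^*\otimes\g_0$ and $\g_{-1}^*\otimes\g_1$. Every real triple of this kind
occurs, and we assume $\theta(0)={\rm id}$. The components of the curvature in
$\g_{-1}$ and $\g_0$ have the form
$$\partial\gamma+T(\theta),\qquad\partial\varrho+R(\theta,\gamma).$$
Here $\partial$ is the Lie algebra differential, and $T,R$ are polynomial in
$\theta^{-1}$ and in the first jets of their arguments.

Normality means that $\partial^*$ annihilates these two expressions. By Kostant's
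Hodge decomposition \cite{CS}, each space of cochains is
$\operatorname{im}\partial^*\oplus\ker\partial$, and $\partial^*\partial$ is
invertible on $\operatorname{im}\partial^*$. So normality determines the
$\operatorname{im}\partial^*$ components of $\gamma$, and then those of $\varrho$.
It imposes no condition on the remaining data $\sigma$, which consist of
$\theta-dx$ and the $\ker\partial$ components of $\gamma$ and $\varrho$. The choice
$\sigma=0$ gives the flat model.

The value of $a\in\fa$ at the point of the section over $0$ is therefore a
polynomial $a[\sigma]$, without constant term, in the freely prescribable Taylor
coefficients of $\sigma$. For the exponential section at any point $u$, these
coefficients are themselves values at $u$ of fixed elements of $\fa$, by
(\ref{radial}). Hence if $a[\sigma]$ has no linear term, then $a\in\fa^2$.

Choose eigenvectors $x_1,x_2,\dots\in\fa$ of $E$ which project to a basis of
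$\fa/\fa^2$. They generate $A$, because each eigenspace meets $\fa^d$ trivially for
large $d$. By the previous paragraph, the linear terms of the polynomials
$x_j[\sigma]$ are linearly independent. So the $x_j$ are algebraically
independent. $\Box$

\end{document}
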